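\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Tor}{\mathrm{Tor}}
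\newcommand{\TMF}{\mathrm{TMF}}

\begin{document}

\title[Elliptic cohomology and derived equivalences]{Elliptic cohomology, dual abelian schemes, and derived equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which even periodic cohomology theories are derived invariants of smooth complex projective varieties: they are exactly those whose formal group has height at most one. Thus an elliptic cohomology theory is a derived invariant if and only if its elliptic curve has no supersingular fibre. This establishes, without group actions, a prediction that Scherotzke and Sibilla confirmed in the equivariant setting. Our examples come from the root and weight lattices of $SL_{2p}$. They show that neither topological modular forms nor the total integral cohomology group is a derived invariant. For every prime and every finite height $h\geq 2$ we also construct simply connected Fourier--Mukai partners, with isomorphic integral cohomology groups, whose Morava K-theories differ in rank only at that prime and height.
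\end{abstract}

\maketitle

\section{Introduction}

In the chromatic hierarchy of cohomology theories, elliptic cohomology comes immediately after complex K-theory. K-theory is built from vector bundles, and the topological K-theory of a complex variety can be recovered from its category of perfect complexes \cite{Bla}. The objects which have been proposed as cocycles for elliptic cohomology, such as the 2-vector bundles of \cite{BDR}, live one categorical level higher. One therefore predicts that varieties with equivalent derived categories can have different elliptic cohomology.

Scherotzke and Sibilla \cite{SS} confirmed an equivariant version of this prediction. They found equivariantly derived equivalent toric varieties whose torus-equivariant elliptic cohomology sheaves are not isomorphic. The group action is indispensable there. Their theory has complex coefficients, and when the action is forgotten it becomes periodic cohomology with complex coefficients, which is a derived invariant.

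Here we treat the prediction itself, for smooth projective varieties with no group action. We have two aims:
\begin{itemize}
\item We locate the exact point in the chromatic hierarchy at which derived invariance ends. An even periodic theory is a derived invariant precisely when it has height at most one (Theorem \ref{mainA}).
\item We construct Fourier--Mukai partners which are distinguished by Morava K-theory, at every prime and every height greater than one (Theorem \ref{mainB}). The difference can be confined to any single prime and finite height (Theorem \ref{mainC}).
\end{itemize}

\subsection{Elliptic cohomology and derived equivalences}
If $R$ is a homotopy commutative ring spectrum, we write $R^X$ for the $R$-module of $R$-valued cochains on $X$. Its homotopy groups form the cohomology $R^*(X)$. We call $R$ a \emph{derived invariant} if $R^X$ and $R^Y$ are equivalent as $R$-modules whenever $X$ and $Y$ are derived equivalent smooth complex projective varieties. The equivalence is not required to be natural, or to be related in any way to a Fourier--Mukai kernel.

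\begin{mainthm}[Theorem \ref{classification} and Proposition \ref{landweber}]
\label{mainA}
Let $E$ be an even periodic ring spectrum. The following are equivalent:
\begin{enumerate}
\item $E$ is a derived invariant;
\item the formal group of $E$ has height at most one at every point of $\mathrm{Spec}(E_0)$;
\item for every finite CW complex $X$, the $E$-module $E^X$ is determined up to equivalence by the groups $K^0(X)$ and $K^1(X)$.
\end{enumerate}
If $E$ is Landweber exact and these conditions fail, then there are simply connected derived equivalent smooth complex projective varieties $X$ and $Y$, with $H^i(X;\bZ)\cong H^i(Y;\bZ)$ for all $i$, such that $E^*(X)$ and $E^*(Y)$ are not isomorphic even as ungraded $E^*$-modules.
\end{mainthm}

For an elliptic cohomology theory, condition $(2)$ says that the elliptic curve has no supersingular fibre. So the prediction is true as soon as there is one supersingular fibre, and false otherwise. The same methods show that the $\TMF^*$-module $\TMF^*(X)$ is not a derived invariant (Example \ref{tmf}).

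\begin{remark}
Theorem \ref{mainA} requires examples at all primes. For instance, the supersingular primes of an elliptic curve over $\bZ[1/N]$ may all be very large. They exist by a theorem of Elkies, and we deduce that for such a curve even the abelian group underlying elliptic cohomology is not a derived invariant (Example \ref{elkies}).
\end{remark}

\subsection{Morava K-theory and dual abelian schemes}
Fix a prime $p$. For $1\leq n\leq\infty$ let $k_n(X)$ be the rank of the Morava K-theory $K(n)^*(X)$ over its coefficients. In particular $k_\infty(X)$ is the sum of the mod $p$ Betti numbers. The number $k_1(X)$ is determined by K-theory, and so it is a derived invariant. None of the others is.

\begin{mainthm}[Theorem \ref{examples} and Example \ref{cy}]
\label{mainB}
For every prime $p$ there are derived equivalent smooth complex projective varieties $X$ and $Y$ of dimension $3p-1$ such that
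$$
k_n(X)>k_n(Y)\quad\text{for all}\quad 2\leq n\leq\infty .
$$
For $p\geq5$ there are also such pairs with trivial canonical bundle, of dimension $6p-7$. In dimension at most $p$, all the numbers $k_n$ are derived invariants.
\end{mainthm}

It was known that the torsion in a single cohomology group can change under a derived equivalence. Schnell \cite{Sch} gave examples with different $H_1$, and Addington \cite{Add} showed that they also have different Brauer groups. Torsion which merely moves between degrees need not be seen by a periodic theory. By contrast, the case $n=\infty$ of Theorem \ref{mainB} shows that the ungraded group $\bigoplus_iH^i(X;\bZ)$ can change. We know of no earlier example of this.

The failure at finite heights is not just a consequence of the failure for singular cohomology.

\begin{mainthm}[Theorem \ref{oneheight}]
\label{mainC}
Let $p$ be a prime and let $2\leq h<\infty$. There are simply connected derived equivalent smooth complex projective varieties $X$ and $Y$ such that
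\begin{enumerate}
\item $H^i(X;\bZ)\cong H^i(Y;\bZ)$ for all $i$;
\item among the Morava K-theories at all primes, $K(h)$ at $p$ is the only one whose ranks on $X$ and $Y$ are different.
\end{enumerate}
\end{mainthm}

We now describe the proof of Theorem \ref{mainB}. The varieties $X$ and $Y$ are dual abelian schemes over a Godeaux--Serre variety with fundamental group $G=(\bZ/p)^2$. Topologically their fibres are the squares of the maximal tori of $SU(2p)$ and $PU(2p)$, and $G$ acts through the Weyl group. The two mod $p$ Leray spectral sequences have $E_2$-pages of the same size. The first degenerates, by a short argument with the Koszul complex. The second does not, because $G$ fixes $p$ circles in the first torus and only one circle in the second. This calculation occupies Section \ref{calculation}. The varieties are small enough that the inequality of Betti numbers passes to $K(n)$ for every $n\geq2$.

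Several ideas that we use have precedents. Treumann \cite{Tre} compared the K-theory and the integral cohomology of dual real torus bundles whose monodromy lattices are not self-dual. Bunke and Schick \cite{BS} gave a condition on a cohomology theory under which the T-duality transformation is an isomorphism. Non-zero differentials for split extensions and for abelian varieties appear in \cite{CV}, \cite{Tot} and \cite{PS}. The passage from finite groups to projective varieties goes back to Serre \cite{Ser} and Atiyah--Hirzebruch \cite{AH}.

\begin{question}
What is the least dimension in which $k_2$ at the prime $p$ fails to be a derived invariant? By Theorem \ref{mainB} it lies between $p+1$ and $3p-1$.
\end{question}

\section{Preliminaries}
\label{preliminaries}
Varieties are defined over $\bC$, and their cohomology is that of their complex points. We fix a complex elliptic curve $C$.

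\subsection{Derived equivalences}
Two smooth projective varieties are \emph{partners} if their bounded derived categories of coherent sheaves are equivalent as $\bC$-linear triangulated categories. Partners have the same dimension, and products of partners are partners. We will use the following known results.

\begin{proposition}
\label{known}
Let $\Delta$ be a finite group.
\begin{enumerate}
\item If $X$ and $Y$ are partners, then $K^i(X)\cong K^i(Y)$ for $i=0,1$, where $K$ is complex topological K-theory \cite[\S2.1]{AT}.
\item A projective abelian scheme $\cA$ over a smooth projective variety and its dual $\widehat\cA$ are partners \cite[Theorem 1.1]{Muk}. If the abelian scheme is $\Delta$-equivariant, then so is its normalized Poincar\'e bundle, and hence $\Db_\Delta(\cA)\simeq\Db_\Delta(\widehat\cA)$ \cite{Plo}.
\item Let $\Delta$ act on a smooth projective variety $M$. Assume that the action of every stabilizer on the tangent space is the product of copies of $\{\pm1\}\subset SL_2(\bC)$ with a trivial representation. Then $M/\Delta$ has a projective resolution $\widetilde M$, given locally by the minimal resolutions of the factors $\bC^2/\pm1$, and $\Db(\widetilde M)\simeq\Db_\Delta(M)$ \cite[Theorem 1.1]{BKR}.
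\end{enumerate}
\end{proposition}

\subsection{Cohomology theories}
Ring spectra and their modules are taken in the stable homotopy category, and ring spectra are commutative unless we say otherwise. The Morava K-theories at $2$ are an exception. We write $DF$ for the dual of a finite spectrum $F$, so that $R^X=R\wedge DX_+$.

A ring spectrum $E$ is \emph{even periodic} if $E_*$ is concentrated in even degrees and has a unit of degree two. It is then complex orientable. For a prime $p$ we write $v_n\in MU_*$ for the coefficient of $x^{p^n}$ in the $p$-series, and we set $I_{p,n}=(p,v_1,\ldots,v_{n-1})$. The formal group of $E$ has height at most one everywhere if and only if $E_*/(p,v_1)=0$ for all $p$. An $MU_*$-algebra is \emph{Landweber exact} if for all $p$ and $n\geq 1$ multiplication by $p$ is injective on it, and multiplication by $v_n$ is injective on its quotient by $I_{p,n}$.

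We write $k_n(X)$ for the rank of $K(n)^*(X)$, where $K(\infty)=H\bF_p$. By the K\"unneth formula $k_n$ is multiplicative. The Atiyah--Hirzebruch spectral sequence gives $k_n(X)\leq k_\infty(X)$, with equality exactly when it degenerates. This happens, for example, if $H^*(X;\bZ)$ has no $p$-torsion. The differential $d_s$ vanishes unless $2p^n-2$ divides $s-1$. Up to a unit the first differential is $v_nQ_n$, where $Q_n$ is Milnor's derivation \cite{Yag}. On a class $x$ of degree one, $Q_n(x)=(\beta x)^{p^n}$.

\begin{lemma}
\label{degeneration}
Let $X$ be smooth and projective of dimension $d$. In the Atiyah--Hirzebruch spectral sequence for $K(n)^*(X)$, no non-zero differential starts in $H^0$ or ends in $H^{2d}$. If $d\leq p^n$, then $k_n(X)=k_\infty(X)$.
\end{lemma}
\begin{proof}
The inclusion of a point splits off $H^0$. Since $X$ is $MU$-oriented, the degree one map $X\to S^{2d}$ is split injective on reduced $K(n)$-cohomology, so $H^{2d}$ is not hit. Any other differential has length at most $2d-2$, which is less than $2p^n-1$ if $d\leq p^n$.
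\end{proof}

The spectrum $K/p$ is a wedge of $p-1$ even suspensions of $K(1)$. Thus $k_1(X)$ is the dimension of $K^0(X;\bZ/p)\oplus K^1(X;\bZ/p)$, and it takes the same value on partners.

\subsection{Godeaux--Serre varieties}
\label{gs}
Let $\Delta$ be a finite group and let $N\geq2$. If $V$ is a sum of sufficiently many copies of the regular representation, the locus in $\bP(V)$ where the action is not free has codimension greater than $N$. Then $\bP(V)$ contains a smooth invariant complete intersection $Z$ of dimension $N$ on which $\Delta$ acts freely \cite[\S20]{Ser}. We call $Z/\Delta$ a \emph{Godeaux--Serre variety}.

\begin{lemma}
\label{injective}
Let a finite abelian group $G$ act linearly on each factor of a product $P$ of projective spaces. Let $Z\subset P$ be a product of smooth invariant complete intersections, each of dimension at least $N$, and assume that $G$ acts freely on $Z$. Then $H^a(G;M)\to H^a(Z/G;M)$ is injective for all $a\leq N$ and all $G$-modules $M$.
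\end{lemma}
\begin{proof}
As $G$ has a fixed point on $P$, the map $H^a(G;M)\to H^a_G(P;M)$ is split injective. The pair $(P,Z)$ is $N$-connected by the Lefschetz theorem. Hence $H^a_G(P;M)\to H^a_G(Z;M)$ is injective for $a\leq N$.
\end{proof}

\section{Morava K-theory of dual abelian schemes}
\label{morava}
Fix a prime $p$. Let $\varepsilon:\bZ^{2p}\to\bZ$ be the sum of the coordinates, and let
$$
L=\ker(\varepsilon),\qquad L^\vee=\bZ^{2p}/\bZ(1,\ldots,1)
$$
be the root and weight lattices of $SL_{2p}$. The group $G=\bZ/p\times\bZ/p$ acts on both: its first factor permutes the first $p$ coordinates cyclically, and its second factor the last $p$. The abelian varieties
$$
A=C\otimes L,\qquad \widehat A=C\otimes L^\vee
$$
have dimension $2p-1$, and are $G$-equivariantly dual to each other.

\begin{definition}
A connected smooth projective variety $Z$ with a free $G$-action is \emph{admissible} if $H^p(G;M)\to H^p(Z/G;M)$ is injective for all $G$-modules $M$.
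\end{definition}

Given an admissible $Z$, we set
\begin{equation}
\label{XY}
B=Z/G,\qquad X=(A\times Z)/G,\qquad Y=(\widehat A\times Z)/G .
\end{equation}
These varieties are smooth and projective, and $X$ and $Y$ are dual abelian schemes over $B$. By Proposition \ref{known} they are partners. In Section \ref{calculation} we will prove that $k_\infty(X)>k_\infty(Y)$; see Theorem \ref{betti}. In this section we derive the consequences of that inequality.

\begin{theorem}
\label{examples}
Let $B=Z/G$ be a Godeaux--Serre variety of dimension $p$. Then the partners $X$ and $Y$ have dimension $3p-1$, and $k_n(X)>k_n(Y)$ for all $2\leq n\leq\infty$. On the other hand, partners of dimension at most $p$ have the same $k_n$ for all $n$.
\end{theorem}
\begin{proof}
In dimension at most $p$ we have $k_n=k_\infty=k_1$ by Lemma \ref{degeneration}. This gives the last statement.

By Lemma \ref{injective} the variety $Z$ is admissible, so Theorem \ref{betti} yields $k_\infty(X)>k_\infty(Y)\geq k_n(Y)$. It remains to show that $k_n(X)=k_\infty(X)$ for $n\geq2$. This follows from Lemma \ref{degeneration}, because $3p-1\leq p^n$ except when $p=n=2$.

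In the exceptional case $X$ has real dimension $10$. The only possible differential is $v_2Q_2$, of length $7$, and by Lemma \ref{degeneration} it vanishes except perhaps on $H^1$ and $H^2$. Since $Q_2$ is a derivation vanishing on $H^3$, we have $Q_2(a)x=aQ_2(x)$ for $a\in H^2$ and $x\in H^1$. By Poincar\'e duality it is enough to prove that $Q_2$ vanishes on $H^1$. Now $X$ is the fibre product over $B$ of two copies of the $7$-manifold $X_0=((L\otimes\bR/\bZ)\times Z)/G$. As $X_0\to B$ has a section, $H^1(X;\bF_2)$ is spanned by the two pull-backs of $H^1(X_0;\bF_2)$. These are killed by $Q_2$, since $H^8(X_0;\bF_2)=0$.
\end{proof}

\begin{example}
\label{cy}
Assume that $p\geq5$. Let $\bZ/p$ act diagonally on $\bC^{2p}$, with each character occurring twice. Let $Z_1\subset\bP^{2p-1}$ be defined by two general equations of the form $\sum_i a_ix_i^p=0$. Then $Z_1$ is smooth of dimension $2p-3\geq p$, and it misses the $p$ fixed lines. It has an invariant volume form, since the equations are invariant and the action on $\bC^{2p}$ has determinant one.

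The $G$-variety $Z=Z_1\times Z_1$ is admissible by Lemma \ref{injective}. Since $G$ acts on $L$ with determinant one, the resulting partners $X$ and $Y$ have trivial canonical bundle. Their dimension is $6p-7\leq p^2$. By Theorem \ref{betti} and Lemma \ref{degeneration}, $k_n(X)>k_n(Y)$ for all $2\leq n\leq\infty$.
\end{example}

\subsection{Simply connected examples}
We will place $X$ and $Y$ inside larger dual fibrations, whose singular fibres kill the fundamental group. Blowing up then brings the cohomology of $X$ and $Y$ into that of a simply connected variety.

\begin{lemma}
\label{ambient}
For a suitable choice of $B$ in Theorem \ref{examples}, there are a finite group $\Delta$, a smooth projective $\Delta$-variety $S$, and a $\Delta$-equivariant projective abelian scheme $\cA\to S$ with the following properties.
\begin{enumerate}
\item Every non-trivial stabilizer in $\cA$ or $\widehat\cA$ has order two, and its fixed locus has codimension two. The resolutions $\cX$ of $\cA/\Delta$ and $\cY$ of $\widehat\cA/\Delta$ given by Proposition \ref{known} are simply connected.
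\item The variety $B$ embeds in the part of $S/\Delta$ over which $\Delta$ acts freely, and the restrictions of $\cX$ and $\cY$ to $B$ are $X\times C^3$ and $Y\times C^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $A'=A\times C^3$, of dimension $g=2p+2$. Choose a polarization of $A'$ which is invariant under the symmetric group $S_{2p}$, and let $\Lambda=H_1(A';\bZ)$ with the resulting alternating form. Call an involution in $Sp(\Lambda)$ a \emph{reflection} if its $(-1)$-eigenspace has rank two. Let $\Gamma$ be the subgroup generated by the reflections. The transpositions in $S_{2p}$ are reflections, so $\Gamma$ contains $G$. Being normal and not central, $\Gamma$ has finite index in $Sp(\Lambda)$ by the normal subgroup theorem \cite[Chapter IV]{Mar}. In particular it is finitely generated. The lattice $\Lambda$ is an orthogonal sum of lattices of rank two, and each summand defines a reflection. Thus we can choose reflections $s_1,\ldots,s_m$ which generate $\Gamma$, and whose $(-1)$-eigenlattices generate $\Lambda$, and likewise $\Lambda^\vee$.

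Let $\Gamma'\subset\Gamma$ be the kernel of reduction modulo $3$. It is torsion-free, so $G$ embeds in $\Delta=\Gamma/\Gamma'$. The quotient $M=\mathfrak H_g/\Gamma'$ of Siegel space is a smooth quasi-projective variety, and it carries a $\Delta$-equivariant polarized abelian scheme. The fibre over a certain $G$-fixed point $o$ is $A'$ with its $G$-action. The Baily--Borel compactification $M^*$ is normal and projective, and its boundary has codimension $g$ \cite{BB}.

Let $V$ be a multiple of the regular representation of $\Delta$, so large that the non-free locus in $\bP(V)$ has codimension at least $g$. Let $Z\subset\bP(V)$ be a smooth complete intersection of dimension $p$ on which $\Delta$ acts freely, and take $B=Z/G$. For each $i$ choose a point $x_i\in M\times\bP(V)$ whose first coordinate is the image of a fixed point of $s_i$ in $\mathfrak H_g$, and whose second coordinate is general in $\bP(V^{s_i})$. Its stabilizer is generated by $s_i$. Let $\overline N$ be the blow-up of $(M^*\times\bP(V))/\Delta$ at the images of the $x_i$. Let $N\subset\overline N$ be the complement of the boundary and of the strict transform of the non-free locus, and let $D\subset N$ be the exceptional divisor. The complement of $N$ has codimension at least $g$.

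Near $x_i$ the quotient is $\bC^a\times(\bC^b/\pm1)$. If $u_j$ and $w_k$ are the coordinates, its maximal ideal is generated by the $u_j$ and the $w_kw_l$. So $N$ is covered there by smooth charts with coordinates $w_k^2$, $u_j/w_k^2$ and $w_l/w_k$ $(l\neq k)$, in which $D$ is defined by $w_k^2$. It follows that the normalization $\widetilde N$ of $N$ in the function field of $M\times\bP(V)$ is a smooth $\Delta$-cover of $N$. It is branched along the smooth divisor $D$, with inertia groups conjugate to the $\langle s_i\rangle$. Moreover $\pi_1(N- D)=\Gamma$, because $N-D$ is the quotient by a free action of $\Gamma$ of the complement in $\mathfrak H_g\times\bP(V)$ of an analytic subset of codimension at least two.

The image $B_0\subset N-D$ of $\{o\}\times Z$ is smooth of dimension $p$. Let $\cB\subset\overline N$ be a complete intersection, of dimension $2p+1$, of general hypersurfaces of large degree containing $B_0$. Since $2p+1<g$, it lies in $N$. It is smooth by Bertini's theorem, which applies along $B_0$ because $2p+1>2\dim B_0$ \cite{KA}. It meets every component of $D$, and does so transversally. The linear system embeds $N-D-B_0$ in projective space. So the Lefschetz theorem for general linear sections of quasi-projective varieties \cite[Part II, \S1.2]{GM} shows that $\cB-D-B_0$ and $N-D-B_0$ have the same fundamental group. As $B_0$ has codimension at least two in $\cB$, we obtain $\pi_1(\cB-D)=\Gamma$.

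Let $S\subset\widetilde N$ be the preimage of $\cB$, and let $\cA\to S$ be the abelian scheme pulled back from $M$. A non-trivial stabilizer in $\cA$ or $\widehat\cA$ is generated by a reflection. It has one eigenvalue $-1$ along the base, and one along the fibre. This proves the first half of $(1)$.

The part of $\cX$ over $\cB-D$ has fundamental group $\Lambda\rtimes\Gamma$, which surjects onto $\pi_1(\cX)$. If $s_i\lambda=-\lambda$, then $(\lambda,s_i)$ fixes the point $\lambda/2$ of $\Lambda\otimes\bR$. Its conjugacy class is therefore represented by a small loop near a singular point of $\cA/\Delta$. This loop is trivial in $\cX$, because the minimal resolution of $\bC^2/\pm1$ is simply connected. These elements $(\lambda,s_i)$ generate $\Lambda\rtimes\Gamma$, so $\cX$ is simply connected. The same argument with $\Lambda^\vee$ applies to $\cY$.

Finally, the pull-backs of $\cX$ and $\cY$ along $B\to B_0\subset\cB$ are $X\times C^3$ and $Y\times C^3$. Multiplying $S$ by a projective space containing $B$, with trivial action, turns this map into an embedding and preserves $(1)$.
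\end{proof}

\begin{proposition}
\label{blowup}
Let $X$ and $Y$ be as in Lemma \ref{ambient}. Let $W$ and $W'$ be disjoint unions, possibly empty, of smooth projective varieties all of the same dimension. There are simply connected partners $X'$ and $Y'$ and an integer $c>0$ such that
$$
k(X')-k(Y')=c\,\big(k(X)-k(Y)\big)\big(k(W)-k(W')\big)
$$
whenever $k$ is the rank of a Morava K-theory, at any prime. If $H^*(W;\bZ)$ and $H^*(W';\bZ)$ are isomorphic as graded groups, then so are $H^*(X';\bZ)$ and $H^*(Y';\bZ)$.
\end{proposition}
\begin{proof}
Embed $W\sqcup W'$ in a projective space $\bP$, and choose $b\in B$. The subvariety
$$
\Sigma=(B\times\{b\}\times W)\sqcup(\{b\}\times B\times W')\subset S/\Delta\times S/\Delta\times\bP
$$
is smooth of pure codimension $e\geq2$, and it lies in the locus over which $\Delta\times\Delta$ acts freely. Let $X'$ and $Y'$ be the blow-ups of $\cX\times\cY\times\bP$ and $\cY\times\cX\times\bP$ along the preimages of $\Sigma$. They are smooth, projective and simply connected.

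Let $S'$ be the blow-up of $S\times S\times\bP$ along the preimage of $\Sigma$. The pull-backs of $\cA\times\widehat\cA$ and $\widehat\cA\times\cA$ to $S'$ are dual $(\Delta\times\Delta)$-equivariant abelian schemes. The resolutions of their quotients given by Proposition \ref{known} are $X'$ and $Y'$. By that proposition, $X'$ and $Y'$ are partners.

The two varieties that we have blown up are isomorphic. The two centres are homeomorphic to
$$
F\times\big((X\times W)\sqcup(Y\times W')\big)\quad\text{and}\quad F\times\big((Y\times W)\sqcup(X\times W')\big),
$$
where $F$ is a real torus. In a complex oriented theory, a blow-up adds $e-1$ copies of the cohomology of the centre, shifted by $2,4,\ldots,2e-2$. Both claims now follow from the K\"unneth formula, with $c=(e-1)2^{\dim F}$.
\end{proof}

Taking $W$ to be a point and $W'$ to be empty, we obtain simply connected partners with $k_n(X')>k_n(Y')$ for all $2\leq n\leq\infty$.

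\subsection{The case of a single height}
\begin{theorem}
\label{oneheight}
Let $2\leq h<\infty$. There are simply connected partners with isomorphic graded integral cohomology groups, such that $K(h)$ at $p$ is the only Morava K-theory, at any prime, having different ranks on them.
\end{theorem}
\begin{proof}
Set $w=2p^h$. We work with formal rational linear combinations of $w$-dimensional smooth projective varieties whose cohomological torsion is killed by $p$. We extend linearly to such combinations the invariants
$$
\delta_n=k_\infty-k_n,\qquad \rho=\sum_i\mathrm{rank}(H^i)\,t^i,\qquad \tau=\sum_i\dim_{\bF_p}(H^i_{\mathrm{tors}})\,t^i .
$$
We will find a combination $\Omega$ with $\rho=\tau=0$ and $\delta_h\neq0$, and with $\delta_n=0$ for all other $n\geq2$.

For $2\leq j\leq h$, let $B_j$ be a Godeaux--Serre variety for $\bZ/p$ of dimension $2p^j$. Its torsion is killed by $p$, by transfer, since complete intersections have torsion-free cohomology. By Lemma \ref{injective}, $Q_j(x)=(\beta x)^{p^j}$ is non-zero for a generator $x$ of $H^1(B_j;\bF_p)$. Hence $\delta_j(B_j)>0$. By Lemma \ref{degeneration}, $\delta_n(B_j)=0$ for $n>j$. Solving a triangular system, we find a combination $\Omega$ of the varieties $B_j\times\bP^{w-2p^j}$ with the required values of $\delta_n$.

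It remains to correct $\tau$ and $\rho$. The varieties $P_{a,d}=(\bP^1)^a\times C^{d-a}$, with $0\leq a\leq d$, have torsion-free cohomology. Their Poincar\'e polynomials $(1+t^2)^a(1+t)^{2d-2a}$ form a basis of the space $\mathcal P_d$ of polynomials satisfying $f(t)=t^{2d}f(1/t)$. By Poincar\'e duality, $\tau=\tau(\Omega)$ satisfies $\tau(t)=t^{2w+1}\tau(1/t)$. It is also divisible by $t^2$, and so it lies in $(t^2+t^3)\mathcal P_{w-2}$. A Godeaux--Serre surface $B'$ for $\bZ/p$ has $\tau(B')=t^2+t^3$. We can therefore make $\tau$ vanish by adding a combination of the varieties $B'\times P_{a,w-2}$. Next, since $\rho$ lies in $\mathcal P_w$, we can make it vanish by adding a combination of the $P_{a,w}$. All these additional varieties have $\delta_n=0$, by Lemma \ref{degeneration} and the K\"unneth formula.

Clear denominators and write $\Omega=[W]-[W']$. Then $W$ and $W'$ have isomorphic graded cohomology groups. At the prime $p$ and for $n\geq2$, we have $k_n(W)\neq k_n(W')$ exactly when $n=h$. At other primes there is no torsion, so all ranks agree. Finally $k_1(X)=k_1(Y)$, and $k_h(X)\neq k_h(Y)$ by Theorem \ref{examples}. We conclude by Proposition \ref{blowup}.
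\end{proof}

\section{A mod $p$ cohomology calculation}
\label{calculation}
This section contains the proof of the inequality used in Section \ref{morava}. Cohomology has coefficients in $\bF_p$.

\begin{theorem}
\label{betti}
Let $Z$ be admissible, and let $X$ and $Y$ be given by $(\ref{XY})$. Then $\dim H^*(X)>\dim H^*(Y)$.
\end{theorem}

Consider the real tori $T=L\otimes\bR/\bZ$ and $\widehat T=L^\vee\otimes\bR/\bZ$, of dimension $r=2p-1$. As $G$-spaces, $A=T\times T$ and $\widehat A=\widehat T\times\widehat T$. The $G$-modules $H^1(T)$ and $H^1(\widehat T)$ are dual. Their determinants are trivial, because $G$ is a $p$-group. Taking exterior powers gives isomorphisms of $G$-modules
\begin{equation}
\label{dual}
H^b(\widehat T)\cong H^{r-b}(T),\qquad H^b(\widehat A)\cong H^{2r-b}(A).
\end{equation}
For a $G$-space $F$ we write
$$
\sE_2^{a,b}(F)=H^a(G;H^b(F))\Longrightarrow H_G^{a+b}(F)
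$$
for the spectral sequence of the Borel construction.

We will use Lieberman's trick; see \cite{Sah}. On a bundle of compact tori, fibrewise multiplication by an integer $\ell$ acts on row $b$ of the spectral sequence as $\ell^b$. Choosing for $\ell$ a generator of $\bF_p^\times$, we see that $d_s=0$ unless $p-1$ divides $s-1$. In particular the second and the $p$-th pages coincide.

\subsection{The torus $T$}
\begin{lemma}
\label{formal}
In the derived category of $G$-modules, the integral and the mod $p$ chain complexes of $T$ are isomorphic to their homology. The same holds for $A$.
\end{lemma}
\begin{proof}
Consider the infinite cyclic cover
$$
\widetilde T=\{(z,s)\in(\bR/\bZ)^{2p}\times\bR\ \mid\ \varepsilon(z)=s \bmod \bZ\}
$$
of $(\bR/\bZ)^{2p}$. The map $(z,s)\mapsto(z-\frac{s}{2p}(1,\ldots,1),s)$ is a $G$-equivariant homeomorphism from $\widetilde T$ to $T\times\bR$. Give the circle a cell structure with two cells, and lift the product cell structure to $\widetilde T$. The group $G$ permutes the cells. The cellular chain complex is
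$$
{\textstyle\bigwedge^\bullet}(\bZ^{2p})\otimes\bZ[t^{\pm1}],\qquad d=(t-1)\iota,
$$
where $t$ is the deck transformation, $\iota$ is contraction with $\varepsilon$, and $G$ acts on the exterior algebra in the natural way.

Let $N_j$ be the kernel of $\iota$ on $\bigwedge^j(\bZ^{2p})$. As $\varepsilon$ is surjective, the Koszul complex is exact, so $N_j$ is also the image of $\iota$. Hence the cycles of degree $j$ are $N_j[t^{\pm1}]$, and the boundaries are $(t-1)N_j[t^{\pm1}]$. The inclusion of $\bigoplus_jN_j\otimes1$, with zero differential, is therefore an equivariant quasi-isomorphism. Both complexes consist of free abelian groups, so we can reduce modulo $p$ and take tensor squares.
\end{proof}

\subsection{The torus $\widehat T$}
\begin{lemma}
\label{nonformal}
The differential $d_p$ of $\sE(\widehat T)$ is non-zero.
\end{lemma}
\begin{proof}
The ring $H^*(G)$ is free of rank four over the polynomial ring $\bF_p[y_1,y_2]$ generated by the Bocksteins of a basis of $H^1(G)$. By the localization theorem \cite[\S4]{Qui}, if $F$ is a compact $G$-manifold then $H^*_G(F)$ has rank $4\dim H^*(F^G)$ over $\bF_p[y_1,y_2]$.

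The fixed points of $T$ are the vectors $(a,\ldots,a,b,\ldots,b)$ with $p(a+b)=0$. They form $p$ circles. A fixed point of $\widehat T$ is represented by a vector $z\in(\bR/\bZ)^{2p}$ such that $\gamma z-z$ has all its coordinates equal, for every $\gamma\in G$. Each of the two generators of $G$ fixes some coordinate, so in fact $\gamma z=z$. Thus $\widehat T^G$ consists of the vectors $(a,\ldots,a,b,\ldots,b)$ modulo the diagonal, and it is a single circle. Consequently $H^*_G(T)$ has rank $8p$, and $H^*_G(\widehat T)$ has rank $8$.

By Lemma \ref{formal}, $\sE(T)$ degenerates, so $\sE_2(T)$ has rank $8p$. By (\ref{dual}) the same is true of $\sE_2(\widehat T)$. It follows that $\sE(\widehat T)$ has a non-zero differential $d_s$.

The origin is a fixed point, so no differential ends in row $0$. The equivariant cohomology class of the origin restricts to a generator $\omega$ of $H^r(\widehat T)$. Hence $\omega$ is a permanent cycle, and no differential starts in row $r$, which equals $H^*(G)\,\omega$. Thus $d_s$ joins two of the rows $1,\ldots,2p-2$, and $s-1<2(p-1)$. Lieberman's trick forces $s=p$.
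\end{proof}

The base $B$ only sees the cohomology of $G$ in low degrees. We therefore move this differential to the first column, using a K\"unneth component of the diagonal. The device is similar to the use of the identity class in \cite{CV}.

\begin{lemma}
\label{column}
The differential $d_p:\sE_p^{0,r}(\widehat A)\to\sE_p^{p,r-p+1}(\widehat A)$ is non-zero.
\end{lemma}
\begin{proof}
Choose $z\in H^a(G;H^j(\widehat T))$ with $d_pz\neq0$. By Poincar\'e duality there is a unique
$$
\theta\in H^{r-j}(\widehat T)\otimes H^j(\widehat T)\subset H^r(\widehat A)
$$
such that $(x\otimes1)\,\theta=\omega\otimes x$ for all $x\in H^j(\widehat T)$. It is $G$-invariant, and so it lies in $\sE_p^{0,r}(\widehat A)$. If $q_1$ and $q_2$ are the projections of $\widehat A$ to $\widehat T$, then
$$
q_1^*z\cdot\theta=\pm\, q_1^*\omega\cdot q_2^*z .
$$
Suppose that $d_p\theta=0$. Applying $d_p$, we find that
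$$
q_1^*(d_pz)\cdot\theta=\pm\, q_1^*\omega\cdot q_2^*(d_pz).
$$
The right-hand side is a non-zero class with coefficients in the K\"unneth summand $H^r\otimes H^{j-p+1}$. The left-hand side has coefficients in the different summand $H^{r-p+1}\otimes H^j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{betti}]
The homology of $X$ is that of the complex $C_*(Z)\otimes_GC_*(A)$. By Lemma \ref{formal} and (\ref{dual}),
$$
\dim H^*(X)=\sum_{a,b}\dim H^a(B;H^b(A))=\sum_{a,b}\dim H^a(B;H^b(\widehat A)).
$$
The last sum is the dimension of the second page of the Leray spectral sequence of $Y\to B$. So it suffices to find a non-zero differential in that spectral sequence. The bundle $Y\to B$ is pulled back from the Borel construction of $\widehat A$, and therefore its spectral sequence receives a map from $\sE(\widehat A)$. In both spectral sequences the second and $p$-th pages coincide. As $Z$ is admissible, the map of $p$-th pages is injective on column $p$. The differential of Lemma \ref{column} thus remains non-zero over $B$.
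\end{proof}

\section{Elliptic cohomology and derived equivalences}
\label{derived}
We now prove Theorem \ref{mainA}. The examples of Section \ref{morava} rule out the theories which see a height greater than one. The remaining theories are handled by the structure theory of $MU_*MU$-comodules.

We recall Landweber's filtration theorem \cite{Lan}. The graded $MU_*MU$-comodules which are finitely presented over $MU_*$ form an abelian category, which contains $MU_*(F)$ for every finite spectrum $F$. Each of its objects has a finite filtration whose quotients are shifts of $MU_*$ or of $MU_*/I_{p,n}$, with $n\geq1$. Below, ``comodule'' will mean an object of this category. If $R$ is a Landweber exact algebra and $M$ is a comodule, it follows that $\Tor_i^{MU_*}(R,M)=0$ for $i>0$.

\subsection{Heights greater than one}
\begin{proposition}
\label{rings}
Let $R$ be a ring spectrum which is a derived invariant. Then $K(n)\wedge R=0$ for all primes and all $2\leq n\leq\infty$.
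\end{proposition}
\begin{proof}
Suppose that the ring $\Xi=K(n)_*(R)$ is non-zero. For every finite complex $X$, the $\Xi$-module $K(n)_*(R^X)$ is free of rank $k_n(X)$. By Theorem \ref{examples}, we get a contradiction once we know that the rank of a free $\Xi$-module is well defined. For this it suffices to find a non-zero commutative quotient of $\Xi$.

If $p$ is odd, $\Xi$ is graded commutative, and we divide by the nil ideal generated by the odd elements. If $p=2$ and $n=\infty$, then $\Xi$ is commutative. If $p=2$ and $n<\infty$, then $ab+ba=v_nQ(a)Q(b)$, where $Q$ is a Bockstein operation with $Q^2=0$; see \cite{Wur} and \cite{Str}. This formula shows that the elements $Q(a)$ are central and have square zero. We divide by the nil ideal which they generate.
\end{proof}

For Landweber exact theories the difference is visible on cohomology. Periodicity is not needed here.

\begin{proposition}
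\label{landweber}
Let $E$ be a Landweber exact theory such that $E_*/(p,v_1)\neq0$ for some $p$. There are simply connected partners $X$ and $Y$, with isomorphic graded integral cohomology groups, such that $E^*(X)$ and $E^*(Y)$ are not isomorphic as ungraded modules.
\end{proposition}
\begin{proof}
The element $v_2$ is not a zero divisor in $E_*/(p,v_1)$, so it is not nilpotent. Hence there is a map of ungraded rings $E_*\to\kappa$, where $\kappa$ is an algebraically closed field of characteristic $p$, such that the induced formal group has height two. For a finite complex $X$ we set
$$
t_i(X)=\dim_\kappa\Tor_i^{E_*}(\kappa,E^*(X)),\qquad t(X)=\sum_it_i(X).
$$
These numbers depend only on the ungraded module $E^*(X)$. We claim that
\begin{equation}
\label{bound}
k_2(X)\leq t(X)\leq3k_2(X).
\end{equation}

By the vanishing of $\Tor$ recalled above, $t_i(X)$ is the dimension of $\Tor_i^{MU_*}(\kappa,MU_*(DX_+))$. The same applies to the Lubin--Tate theory of our formal group over $\kappa$. So we may assume that $E$ is this Lubin--Tate theory. It is an $E_\infty$-ring \cite{GH}, and $E_0=W(\kappa)[[u_1]]$ is a regular local ring of dimension two. A minimal free resolution of $E^0(X)\oplus E^1(X)$ has the form $0\to E_0^{t_2}\to E_0^{t_1}\to E_0^{t_0}$. In particular $t_2\leq t_1$, and $t_i=0$ for $i>2$.

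The K\"unneth spectral sequence \cite[IV.4.1]{EKMM} leads from these $\Tor$ groups to the $E/(p,u_1)$-cohomology of $X$, which has rank $k_2(X)$. Its only possible differential goes from $\Tor_2$ to $\Tor_0$. Thus $t_1\leq k_2(X)$ and $0\leq t(X)-k_2(X)\leq2t_2$. This proves (\ref{bound}).

Now take the partners $X$ and $Y$ of Theorem \ref{oneheight} for $h=2$, named so that $k_2(X)>k_2(Y)$. For large $N$ we have
$$
t(X^N)\geq k_2(X)^N>3k_2(Y)^N\geq t(Y^N).
$$
The partners $X^N$ and $Y^N$ have all the required properties.
\end{proof}

\subsection{Heights at most one}
We begin with a universal case. Adjoin to $MU_*$ a unit $u$ of degree two and, for every prime $p$, two variables $a_p$ and $b_p$ of degree zero. Set
$$
U_*=MU_*[u^{\pm1}][a_p,b_p\mid p\text{ prime}]\,/\,(pa_p+u^{1-p}v_1b_p-1\mid p\text{ prime}),
$$
where in each relation $v_1$ is taken at the prime $p$. Each pair $a_p,b_p$ with its relation defines a smooth extension. So $U_*$ is flat over $MU_*$, and in particular torsion-free. For every $p$, the element $v_1$ is a unit in $U_*/p$.

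\begin{lemma}
\label{comodules}
Let $M$ be a comodule. For $i=0,1$ there is an isomorphism of $U_0$-modules
$$
(U_*\otimes_{MU_*}M)_i\cong U_0\otimes_\bZ(K_*\otimes_{MU_*}M)_i .
$$
\end{lemma}
\begin{proof}
We may assume that $M$ is concentrated in even degrees and that $i=0$. The functors $\Phi(M)=(U_*\otimes M)_0$ and $\Psi(M)=(K_*\otimes M)_0$ are exact. They send even shifts of $MU_*$ to $U_0$ and $\bZ$, and even shifts of $MU_*/p$ to $U_0/p$ and $\bZ/p$. Both kill $MU_*/I_{p,n}$ for $n\geq2$. By the filtration theorem, the $\bZ$-torsion of a comodule is killed by a single integer, and so it is again a comodule. We consider three cases.

First assume that $pM=0$. The filtration theorem shows that $\Phi(M)$ is an iterated extension of copies of $U_0/p$ in the category of $U_0/p$-modules. It is therefore free, of rank $\dim_{\bF_p}\Psi(M)$.

Next assume that $M$ is killed by a power of $p$. Consider the Ulm quotients
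$$
\Theta_j(M)=(p^{j-1}M)[p]\,/\,(p^jM)[p],\qquad j\geq1,
$$
whose formation commutes with exact functors. Write $\Psi(M)\cong\bigoplus_j(\bZ/p^j)^{m_j}$. By the first case, $\Theta_j(\Phi(M))$ is free of rank $m_j$ over $U_0/p$. Represent a basis by elements $p^{j-1}x$ with $p^jx=0$. The elements $x$ define a map
$$
f:\bigoplus_j(U_0/p^j)^{m_j}\to\Phi(M).
$$
As $U_0$ is torsion-free, $f$ is bijective on every $\Theta_j$. By descending induction on $j$, it is bijective on the subgroups $(p^j\,\cdot\,)[p]$. A second descending induction, using the exact sequences $0\to(p^jN)[p]\to p^jN\to p^{j+1}N\to0$, shows that $f$ is bijective.

Finally assume that $M$ is non-zero and $\bZ$-torsion-free. We show by induction on its rank over $MU_*$ that $\Phi(M)$ and $\Psi(M)$ are free of the same rank. Up to a shift, the first step of a Landweber filtration of $M$ is $MU_*$. Let $M'\subset M$ be the preimage of the $\bZ$-torsion of $M/MU_*$. Multiplication by a suitable integer identifies $M'$ with an invariant ideal $J\subset MU_*$ which contains a non-zero integer. Dividing $J$ by the largest integer that divides it, we may assume that $J$ is contained in no ideal $(p)$. Then every quotient in a Landweber filtration of $MU_*/J$ is a shift of some $MU_*/I_{p,n}$ with $n\geq2$. Hence $\Phi(M')\cong U_0$ and $\Psi(M')\cong\bZ$. The comodule $M/M'$ is torsion-free of smaller rank, and the induction applies.

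For general $M$, let $M_{\mathrm{tors}}$ be its $\bZ$-torsion. By the third case $\Phi$ and $\Psi$ send $M/M_{\mathrm{tors}}$ to free modules, which therefore split off. The second case applies to the primary components of $M_{\mathrm{tors}}$.
\end{proof}

\begin{theorem}
\label{classification}
For an even periodic ring spectrum $E$, the following are equivalent:
\begin{enumerate}
\item $E$ is a derived invariant;
\item $E_*/(p,v_1)=0$ for all primes $p$;
\item for every finite CW complex $X$, the $E$-module $E^X$ is determined up to equivalence by $K^0(X)$ and $K^1(X)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{known}, $(3)$ implies $(1)$.

Assume $(1)$ and fix $p$. Let $\alpha$ be the Adams self-map of the Moore spectrum $\bS/p$, and let $F$ be its cofibre. The map $\alpha$ acts on $MU_*(\bS/p)=MU_*/p$ as a positive power of $v_1$, and $F$ is acyclic for $K(0)$ and $K(1)$. By Proposition \ref{rings}, the $p$-local associative ring spectrum $E\wedge F\wedge DF$ is acyclic for every $K(n)$ with $0\leq n\leq\infty$. It vanishes by the nilpotence theorem \cite[Theorem 3]{HS}, and so does its module $E\wedge F$. Thus $\alpha$ acts bijectively on $E_*(\bS/p)$. The even part of this module is $E_*/p$, and there $\alpha$ acts as a power of $v_1$. This proves $(2)$.

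Assume $(2)$. Then a complex orientation $MU_*\to E_*$ extends to a map of graded rings $U_*\to E_*$. This gives a map from the multiplicative homology theory $U_*(F)=U_*\otimes_{MU_*}MU_*(F)$ to $E_*(F)$. Let $\cC_U$ be the category whose objects are finite spectra and whose morphisms from $F$ to $F'$ are the elements of $U_0(DF\wedge F')$. Define $\cC_E$ in the same way. We have a functor $\cC_U\to\cC_E$, and the morphisms of $\cC_E$ are precisely the $E$-module maps $E\wedge F\to E\wedge F'$.

Let $F$ be a finite spectrum. Let $F_0$ be the wedge of copies of $\Sigma^i\bS$ and $\Sigma^i\bS/m$, with $i\in\{0,1\}$, corresponding to a decomposition of $K_0(F)$ and $K_1(F)$ into cyclic groups. By the Conner--Floyd isomorphism and Lemma \ref{comodules}, $U_i(F)\cong U_0\otimes K_i(F)$. An element of $U_i(F)$ killed by $m$ extends to a morphism $\Sigma^i\bS/m\to F$ in $\cC_U$, and $U_*(\bS/m)=U_*/m$. So the generators of the cyclic summands define a morphism $F_0\to F$ in $\cC_U$ which is bijective on $U_*$. By induction on cells it is bijective on morphisms out of any finite spectrum. It is therefore an isomorphism in $\cC_U$, and hence in $\cC_E$. Taking $F=DX_+$ proves $(3)$.
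\end{proof}

\subsection{The case of elliptic cohomology}
Following \cite{AHS}, an \emph{elliptic spectrum} is an even periodic ring spectrum $E$, together with an elliptic curve over $E_0$ and an identification of its formal completion with the formal group of $E$. The completion has height two at the supersingular fibres, and height at most one elsewhere. Theorem \ref{classification} therefore gives the following.

\begin{corollary}
An elliptic spectrum is a derived invariant if and only if its elliptic curve has no supersingular fibre.
\end{corollary}

\begin{example}
\label{tmf}
The theory $\TMF[1/6]$ is Landweber exact, with coefficient ring $\bZ[1/6][c_4,c_6,(c_4^3-c_6^2)^{-1}]$. Its elliptic curve has supersingular fibres in every characteristic $p\geq5$. An isomorphism of $\TMF^*$-modules persists after inverting $6$. So by Proposition \ref{landweber} there are simply connected partners, with isomorphic integral cohomology groups, whose $\TMF$-cohomologies are not isomorphic as modules. On the other hand Tate K-theory, and every elliptic spectrum over a $\mathbb Q$-algebra, is a derived invariant.
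\end{example}

\begin{example}
\label{elkies}
Let $E$ be an elliptic spectrum attached to a smooth elliptic curve over $E_0=\bZ[1/N]$. By \cite{Elk} the curve has a supersingular prime $p\geq5$ not dividing $N$. Then $E/p$ is a ring spectrum whose coefficients $\bF_p[u^{\pm1}]$ form a graded field, and whose formal group has height two. Hence it is a wedge of suspensions of $K(2)$ \cite[\S1]{HS}, and
$$
\dim_{\bF_p}\big((E/p)^0(X)\oplus(E/p)^1(X)\big)=k_2(X).
$$
The left-hand side depends only on the abelian group $E^0(X)\oplus E^1(X)$. This group is therefore different for the two partners of Theorem \ref{examples}.
\end{example}

\begin{remark}
Scherotzke and Sibilla also ask whether the elliptic \emph{genus} is a derived invariant. We do not answer that question. The Chern classes of the partners in Theorem \ref{examples} are pulled back from $B$, so all their Chern numbers vanish. They have different elliptic cohomology, and the same elliptic genus.
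\end{remark}

\begin{thebibliography}{EKMM97}

\bibitem[Add17]{Add}
N.~Addington, \emph{The Brauer group is not a derived invariant}, Brauer groups and obstruction problems, Progr. Math. \textbf{320}, Birkh\"auser, 2017, pp.~1--5

\bibitem[AH62]{AH}
M.~F. Atiyah and F.~Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962), pp.~25--45

\bibitem[AHS01]{AHS}
M.~Ando, M.~J. Hopkins, and N.~P. Strickland, \emph{Elliptic spectra, the Witten genus and the theorem of the cube}, Invent. Math. \textbf{146} (2001), pp.~595--687

\bibitem[AT14]{AT}
N.~Addington and R.~Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math. J. \textbf{163} (2014), pp.~1885--1927

\bibitem[BB66]{BB}
W.~L. Baily and A.~Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. \textbf{84} (1966), pp.~442--528

\bibitem[BDR04]{BDR}
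N.~A. Baas, B.~I. Dundas, and J.~Rognes, \emph{Two-vector bundles and forms of elliptic cohomology}, Topology, geometry and quantum field theory, London Math. Soc. Lecture Note Ser. \textbf{308}, 2004, pp.~18--45

\bibitem[BKR01]{BKR}
T.~Bridgeland, A.~King, and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001), pp.~535--554

\bibitem[Bla16]{Bla}
A.~Blanc, \emph{Topological K-theory of complex noncommutative spaces}, Compos. Math. \textbf{152} (2016), pp.~489--555

\bibitem[BS05]{BS}
U.~Bunke and T.~Schick, \emph{On the topology of T-duality}, Rev. Math. Phys. \textbf{17} (2005), pp.~77--112

\bibitem[CV66]{CV}
L.~S. Charlap and A.~T. Vasquez, \emph{The cohomology of group extensions}, Trans. Amer. Math. Soc. \textbf{124} (1966), pp.~24--40

\bibitem[EKMM97]{EKMM}
A.~D. Elmendorf, I.~Kriz, M.~A. Mandell, and J.~P. May, \emph{Rings, modules, and algebras in stable homotopy theory}, Amer. Math. Soc., 1997

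\bibitem[Elk87]{Elk}
N.~D. Elkies, \emph{The existence of infinitely many supersingular primes for every elliptic curve over $\mathbb Q$}, Invent. Math. \textbf{89} (1987), pp.~561--567

\bibitem[GH04]{GH}
P.~G. Goerss and M.~J. Hopkins, \emph{Moduli spaces of commutative ring spectra}, Structured ring spectra, London Math. Soc. Lecture Note Ser. \textbf{315}, 2004, pp.~151--200

\bibitem[GM88]{GM}
M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988

\bibitem[HS98]{HS}
M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998), pp.~1--49

\bibitem[KA79]{KA}
S.~L. Kleiman and A.~B. Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979), pp.~775--790

\bibitem[Lan76]{Lan}
P.~S. Landweber, \emph{Homological properties of comodules over $MU_*(MU)$ and $BP_*(BP)$}, Amer. J. Math. \textbf{98} (1976), pp.~591--610

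\bibitem[Mar91]{Mar}
G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991

\bibitem[Muk87]{Muk}
S.~Mukai, \emph{Fourier functor and its application to the moduli of bundles on an abelian variety}, Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10}, 1987, pp.~515--550

\bibitem[Plo07]{Plo}
D.~Ploog, \emph{Equivariant autoequivalences for finite group actions}, Adv. Math. \textbf{216} (2007), pp.~62--74

\bibitem[PS24]{PS}
A.~Petrov and A.~Skorobogatov, \emph{On spectral sequences for semiabelian varieties over non-closed fields}, arXiv:2411.15353

\bibitem[Qui71]{Qui}
D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. \textbf{94} (1971), pp.~549--572

\bibitem[Sah74]{Sah}
C.-H. Sah, \emph{Cohomology of split group extensions}, J. Algebra \textbf{29} (1974), pp.~255--302

\bibitem[Sch12]{Sch}
C.~Schnell, \emph{The fundamental group is not a derived invariant}, Derived categories in algebraic geometry, Eur. Math. Soc., 2012, pp.~279--285

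\bibitem[Ser58]{Ser}
J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, pp.~24--53

\bibitem[SS22]{SS}
S.~Scherotzke and N.~Sibilla, \emph{Equivariant elliptic cohomology, toric varieties, and derived equivalences}, arXiv:2210.10862

\bibitem[Str99]{Str}
N.~P. Strickland, \emph{Products on $MU$-modules}, Trans. Amer. Math. Soc. \textbf{351} (1999), pp.~2569--2606

\bibitem[Tot96]{Tot}
B.~Totaro, \emph{Cohomology of semidirect products}, J. Algebra \textbf{182} (1996), pp.~469--475

\bibitem[Tre19]{Tre}
D.~Treumann, \emph{Complex K-theory of mirror pairs}, arXiv:1909.03018

\bibitem[W\"ur86]{Wur}
U.~W\"urgler, \emph{Commutative ring-spectra of characteristic 2}, Comment. Math. Helv. \textbf{61} (1986), pp.~33--45

\bibitem[Yag80]{Yag}
N.~Yagita, \emph{On the Steenrod algebra of Morava K-theory}, J. London Math. Soc. \textbf{22} (1980), pp.~423--438

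\end{thebibliography}

\end{document}
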